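\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bF}{\mathbb F}\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\fm}{\mathfrak m}\newcommand{\bD}{\mathbf D}
\newcommand{\an}{{\rm an}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\rH}{H}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\HT}{HT}\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\kum}{kum}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Out}{Out}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmMAIN}{Main Result}
\theoremstyle{definition}
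\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Section conjecture over complete fields]{Rational points and Galois
sections over complete discretely valued fields\\[1ex]
{\small --- The section conjecture beyond finite residue fields ---}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quotation}
\noindent\small{\bf Abstract} --- We prove the section conjecture for
hyperbolic curves over every complete discretely valued field of mixed
characteristic whose residue field has a finite maximal perfect subfield.
This includes all higher local fields of mixed characteristic. When the
maximal perfect subfield is only assumed to be algebraic over $\bF_p$, we
determine exactly when the conjecture holds.
\end{quotation}

\section{Introduction}

\noindent This paper concerns curves over complete discretely valued fields of
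mixed characteristic whose residue field may be infinite and imperfect. We
recover their rational points from the \'etale fundamental group by means of
Berkovich spaces, Kummer theory and derivations.

\subsection{The fundamental group}
Let $k$ be a field of characteristic $0$ with algebraic closure $\bar k$ and
absolute Galois group $\Gal_k$. A hyperbolic curve $X/k$, always assumed smooth
and geometrically connected, gives an extension
\[
1\to\pi_1(X_{\bar k})\to\pi_1(X)\to\Gal_k\to1,
\]
which we call $\pi_1(X/k)$. Let $\tilde X$ be the normalization of the smooth
compactification of $X$ in the universal pro-\'etale cover of $X$. This is a
scheme over $\bar k$, and $\pi_1(X)$ acts on the set $\tilde X(\bar k)$. The
stabilizers are the decomposition groups of closed points. Such a group maps
onto $\Gal_k$ exactly when the underlying point of the compactification is
$k$-rational.

\subsection{The conjecture}
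We say that $X/k$ \textbf{satisfies the section conjecture} if, for every
continuous section $s$ of $\pi_1(X/k)$, the group $s(\Gal_k)$ fixes exactly one
point of $\tilde X(\bar k)$. Every section then belongs to a unique $k$-rational
point of the compactification. For projective $X$ it follows that $X(k)$ is in
bijection with the set of $\pi_1(X_{\bar k})$-conjugacy classes of sections.
Grothendieck predicted this bijection for finitely generated $k$. Our subject is
its local form.

\subsection{Evidence for the local conjecture}
Let first $k$ be finite over $\bQ_p$. Koenigsmann \cite{Ko} proved the
birational analogue. Pop and Stix \cite{PS} showed that every section lies in
the decomposition group of a valuation which extends the $p$-adic one. Recently
the full conjecture for projective curves over such $k$ was proved in
\cite{OA2}. That proof uses the resolution of nonsingularities of Mochizuki and
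Tsujimura \cite{MT} to lift a section localized by \cite{PS} to a birational
section, and then applies \cite{Ko}.

The localization theorem has been carried to larger base fields. Hoshi and
Mochizuki \cite{HM} give a combinatorial version under the assumption that an
$\ell$-adic cyclotomic character has infinite image, and Pajwani \cite{Pa}
treats it as a fixed point theorem on Berkovich spaces. These results do not
produce rational points, and the argument of \cite{OA2} does not extend as it
stands. Koenigsmann's theorem depends on the Galois characterization of
$p$-adic fields. Moreover, a curve has only countably many geometric covers, so
resolution of nonsingularities is false over an uncountable residue field.

\subsection{The main result}
Let $k$ be a complete discretely valued field of characteristic $0$ with residue
field $\kappa$ of characteristic $p>0$.

\subsubsection{Constants}
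The maximal perfect subfield of $\kappa$ is
\[
\kappa_0=\bigcap_n\kappa^{p^n}.
\]
The Witt ring $W(\kappa_0)$ embeds canonically into $k$. Let $k_0$ be the
algebraic closure of $W(\kappa_0)[1/p]$ in $k$. A curve $X/k$ is
\textbf{isotrivial} if $X_{\bar k}$ can be defined over $\bar k_0$.

\subsubsection{The statement}
\begin{thmMAIN}
Let $k$ be as above.
\begin{enumerate}
\item Assume that $\kappa_0$ is algebraic over $\bF_p$. Then all hyperbolic
curves over $k$ satisfy the section conjecture if and only if $\kappa_0$ has an
extension of degree $p\ell$ for some prime $\ell\neq p$.
\item Let $\kappa_0$ be arbitrary, and assume that the $\ell$-adic cyclotomic
character of $k$ has infinite image for some prime $\ell\ne p$. Then all
non-isotrivial hyperbolic curves over $k$ satisfy the section conjecture.
\item There is a perfect field $\kappa$ in which $\bF_p$ is algebraically
closed, and an isotrivial projective hyperbolic curve over $W(\kappa)[1/p]$
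which has a section but no rational point.
\end{enumerate}
\end{thmMAIN}

No finiteness of $[\kappa:\kappa^p]$ is required. Part (3) shows that neither
``algebraic'' in (1) nor ``non-isotrivial'' in (2) can be omitted.

\begin{cor}
All hyperbolic curves over $k$ satisfy the section conjecture if $\kappa_0$ is
finite. This applies if $\kappa$ is finitely generated over $\bF_p$, and if
$\kappa=\bF_q((t_1))\cdots((t_d))$, that is, if $k$ is a higher local field of
mixed characteristic.
\end{cor}

The case $d=0$ contains the existence theorem of \cite{PS} and the local theorem
of \cite{OA2}. Neither is used in the proof.

\subsection{Relation to earlier methods}
We localize a section on the model of $X$ over its completed field of moduli,
where enough covers exist. The link between zeros of Hodge--Tate forms and the
reduction of covers is due to Lepage \cite{Le}. The passage from points of
positive genus to loops, and from loops to covers with an exterior sheet, is
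taken from \cite{OA1}. The idea of realizing local extensions in \'etale covers
by patching is from \cite{OA2}. We include proofs because our ground fields are
larger.

The central step is to turn the localized section into a field embedding. We
compose Kummer classes with two derivations: a continuous derivation of $k$, and
differentiation with respect to a uniformizer of $k(p^{1/p^n})$, which exists
only modulo $p^n$. The Steinberg relation forces the two resulting maps to
satisfy the Leibniz rule along a ring homomorphism, and this homomorphism is the
rational point. Differentials of fields with imperfect residue field were used
to detect points by Mochizuki \cite{Mo}, and field homomorphisms were recovered
from $K_2$ by Bogomolov and Tschinkel \cite{BT}.

\subsection{Outline of the paper}
Section~\ref{sec:visible} constructs the covers, and Section~\ref{sec:fixed}
attaches to a section a unique Berkovich point. Section~\ref{sec:kummer} embeds
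the residue field of this point into $\bar k$. The positive assertions follow in
Section~\ref{sec:proof}, the negative ones in Section~\ref{sec:exotic}.
Appendix~\ref{sec:app} contains the facts about derivations.

\medskip
\noindent{\bf Notation.} A \textbf{cover} is a finite \'etale cover. Analytic
covers of a projective curve, in particular finite topological ones, are
algebraic. For Berkovich curves we refer to \cite{Be90, Be93, BPR}. The completed
residue field at a point $y$ is $\cH(y)$. A valued field $L$ has valuation ring
$\OO_L$ and maximal ideal $\fm_L$. We put
$\widehat{L^*}=\varprojlim L^*/L^{*p^n}=\rH^1(L,\bZ_p(1))$.

\section{Visible points and roots of functions}\label{sec:visible}

In this section $C$ is a complete algebraically closed extension of $\bQ_p$, and
$X/C$ is a smooth projective connected curve of genus $\geq2$, viewed as a
Berkovich space. Radii of discs lie in $|C^*|$. A \textbf{loop} is a subspace
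homeomorphic to a circle. In a cover, the preimage of a loop contains a loop,
and points above a type $2$ point of positive genus have positive genus.

\begin{defi}
A point $a\in X(C)$ is \textbf{visible} if for every neighbourhood $B$ of $a$
there is a cover in which the preimage of $B$ contains a loop.
\end{defi}

The word is borrowed from the visible valuations of \cite{PS}. The set $V$ of
visible points is closed in $X(C)$. A point of a cover is visible if and only if
its image is, since covers split over small discs and the components of a Galois
cover over a disc are conjugate.

\subsection{Zeros of Hodge--Tate forms}
On a closed disc $D=\{|t|\le1\}$ we have $\rH^1(D,\mu_n)=\OO(D)^*/n$. A unit $g$
satisfies $|g/g(0)-1|\le|t|$, and $\|\dlog g\|\le1$ for the Gauss norm on
$\Omega^1(D)=\OO(D)\,dt$.

The Hodge--Tate sequence provides a functorial $\bZ_p$-linear map
\[
\HT:\rH^1(X,\bZ_p(1))\to\rH^0(X,\Omega^1)
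\]
whose image spans the target over $C$, and which on a closed disc is the
continuous extension of $\dlog$ to $\varprojlim\OO(D)^*/p^n$; see \cite{Sch}
Thm 3.20, Prop 3.23 and Lem 3.24. So if $\gamma$ modulo $p^n$ restricts on $D$
to the class of a unit $f$, then
\begin{equation}\label{eq:HT}
\|\HT(\gamma)-\dlog f\|\le|p|^n .
\end{equation}

\begin{lem}\label{lem:zeros}
Every zero $a$ of a nonzero form $\HT(\gamma)$ is visible.
\end{lem}
\begin{proof}
On a closed disc around $a$, represent $\gamma$ modulo $p^n$ by units $f_n$ with
$f_{n+1}=f_ng_n^{p^n}$ and $f_n(a)=g_n(a)=1$. Shrink the radius by the factor
$|p|^2$. Then $\log f_n$ converges to a function $h$ with $dh=\HT(\gamma)$, and
$\exp(h)/f_n$ is a $p^n$-th power. The function $h$ vanishes at $a$ to an order
$e\geq2$. So on any small open disc $B=\{|t|<r\}$ around $a$, with a suitable
coordinate, we have $h=t^e$, and $\gamma$ modulo $p^n$ is the torsor
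$z^{p^n}=\exp(t^e)$. Let $B_n$ be its component through $(t,z)=(0,1)$.

The cover $B_n\to B$ is Galois with a cyclic $p$-group. If the preimage of an
annulus $r'<|t|<r$ were disconnected, the subcover of degree $p$ would split
over it, and would extend to a connected cover of $\bP^1$ of degree $p$. Hence
$B_n$ has one end.

Suppose that $B_n$ is a disc $\{|u|<1\}$ with $u=0$ at $(0,1)$. Then $dt/du$ and
$(z-1)/u^e$ are units. Call their constant absolute values $A$ and $\rho$, so
that $\rho=\sup|z-1|\le1$. The leading terms of $p^n\log z=t^e$ at $u=0$ give
$A^e=|p|^n\rho$. Taking suprema in $p^ndz/z=et^{e-1}dt$ gives
$|e|r^{e-1}A\le|p|^n\rho$. Thus
\[
|e|\,r^{e-1}\le A^{e-1}\le|p|^{n(e-1)/e},
\]
which is false for large $n$. By semistable reduction, $B_n$ then contains a
loop or a point of positive genus.

Apply this to $B$ and then to a smaller disc. If no loop has appeared, we get two
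distinct points of $B$ and a Galois cover $Y\to X$ in which all points above
them have positive genus. Join two distinct such points $y_1,y_2$ by an arc lying
over $B$. Let $\ell\neq p$ be a prime. On the special fibre of a semistable model
of $Y$ choose a $\bZ/\ell$-torsor which is nontrivial on the normalizations of the
components $y_1,y_2$ and trivial on those of the others. Its lift to $Y$ is inert
at $y_1,y_2$ and split at all other points. The preimage of the arc consists of
$\ell$ arcs with common end points, so it contains a loop.
\end{proof}

\subsection{Roots on an exterior sheet}

\begin{prop}\label{prop:roots}
Let $f\in C(X)^*$ have divisor supported in $V$, let $K\subset X$ be a compact set
which avoids this divisor, and let $n\ge1$. Then there are a connected cover
$Y\to X$, a section $\sigma$ of it over a neighbourhood of $K$, and a class in
$\rH^1(Y,\mu_n)$ whose pullback by $\sigma$ is the Kummer class of $f$.
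\end{prop}
\begin{proof}
We may assume $f$ nonconstant. Take disjoint open discs $B_i=\{|t_i|<1\}$ which
avoid $K$ and are centred at the zeros and poles of $f$. For $\rho<1$ put
$E_\rho=X\setminus\bigcup_i\{|t_i|\le\rho\}$, a connected open set. Choose
$\varepsilon<1$ in $|C^*|$ such that the series $(1+T)^{1/n}$ converges for
$|T|\le\varepsilon$. A $\mu_n$-torsor on a closed disc then splits once the
radius is multiplied by $\varepsilon$.

\emph{Step 1} (after \cite{OA1}). We construct $Y$ with a section $\sigma$ over
$E=E_{\varepsilon^3}$, such that every component of $Y$ over any $B_i$ has degree
divisible by $n$.

Take a Galois cover $Y_1\to X$, with group $\Gamma$, which has a loop over each
disc $\{|t_i|<\varepsilon^3\}$. Choose an open annulus over this disc whose
skeleton is a short segment of the loop. Retracting the annulus to its skeleton
and collapsing its complement maps $Y_1$ to a circle. Pull back the cyclic cover
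of the circle of degree $n|\Gamma|$. The result is connected over the loop and
split over the preimage of $E$. Let $Y_2$ be the compositum of these covers and
their $\Gamma$-conjugates. It is Galois over $X$, and its components over $B_i$
have degree divisible by $n|\Gamma|$. The stabilizer
$\Lambda\subset\Gal(Y_2/X)$ of a component over $E$ injects into $\Gamma$. Hence
$Y=Y_2/\Lambda$ has both properties.

\emph{Step 2.} The ends of $Y^\circ=Y\setminus\sigma(X\setminus\bigcup B_i)$ are
the annuli $\sigma\{\varepsilon^3<|t_i|<1\}$. Glue in the discs
$\{\varepsilon^3<|t_i|\le\infty\}$ along them. We get a smooth proper, hence
projective, curve $Z$, possibly disconnected. The divisor of $f$ on $Y$ can be
viewed as a divisor on $Z$ which avoids the new discs. By Step 1 its degree on
each component of $Z$ is divisible by $n$. Since Jacobians are divisible, it is
congruent modulo $n$ to the divisor of a rational function $g$ on $Z$.

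The Kummer torsor of $g$ is unramified on the discs $\{|t_i|\geq\varepsilon^2\}$,
so it splits on $\{|t_i|\geq\varepsilon\}$. The Kummer torsor of $f/g$ is
therefore unramified on $Y^\circ$, and isomorphic to that of $f$ on
$Y^\circ\cap\sigma(E_\varepsilon)$. Glue it to the Kummer torsor of $f$ on
$\sigma(E_\varepsilon)$.
\end{proof}

\subsection{Visibility over the field of moduli}

\begin{prop}\label{prop:allvisible}
If $X$ cannot be defined over a proper complete algebraically closed subfield of
$C$, then $V=X(C)$.
\end{prop}
\begin{proof}
Let $D$ range over the closed discs in $X$ without visible points. They cover
$X(C)\setminus V$. Consider the forms $\sigma^*\HT(\gamma)$, where $\sigma:D\to Y$
is a section of a connected cover and $\gamma\in\rH^1(Y,\bZ_p(1))$. Fibre
products show that they form a $\bZ_p$-module. Let $A(D)\subset\Omega^1(D)$ be the
closure of its $\bQ_p$-span. A nonzero limit of nowhere vanishing forms on $D$
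vanishes nowhere. So by Lemma~\ref{lem:zeros}, nonzero elements of $A(D)$ have no
zeros.

Let $\cA$ be the $\bQ_p$-space of rational differentials on $X$ which restrict to
an element of $A(D)$ for every $D$. It contains the image of $\HT$, and:
\begin{enumerate}
\item[(a)] nonzero elements of $\cA$ have divisor supported in $V$;
\item[(b)] if $\dv(f)$ is supported in $V$, then $\dlog f\in\cA$.
\end{enumerate}
Here (b) follows from Proposition~\ref{prop:roots} and \eqref{eq:HT}, because
$\rH^1(Y,\bZ_p(1))$ surjects onto $\rH^1(Y,\mu_{p^n})$.

Fix $\omega_0\neq0$ in the image of $\HT$ and write $f'=df/\omega_0$. Let
$U=\cA/\omega_0\subset C(X)$, and let $R$ be the $\bQ_p$-algebra generated by $U$.
For $f\in U$ and small $c\in\bQ_p$, the function $1-cf$ is a nonzero element of
$U$. By (a) and (b) the series
\[
\dlog(1-cf)=-\sum_{j\ge1}c^jf^{j-1}df
\]
vanishes in the Banach space $\Omega^1(D)/A(D)$ for all small $c$. So its
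coefficients vanish, that is, $d(f^j)\in\cA$. By polarization, $R$ is spanned by
powers of elements of $U$. Hence $dR\subset\cA$ and $R'\subset U\subset R$. A
nonconstant $f\in R$ equals $d(f^2)/2df$, so $\dv(f)$ is supported in $V$. The
fraction field $F$ of $R$ is thus a differential field, all of whose nonzero
elements have divisor supported in $V$.

We have $CF=C(X)$. Indeed, $CF$ contains all ratios of regular differentials. These
generate $C(X)$ unless $X$ is hyperelliptic. In that case they generate a subfield
$C(x)$ of index $2$, and $x'\in CF$ does not lie in $C(x)$.

By the Wronskian criterion, $F$ and $C$ are linearly disjoint over $C_0=F\cap C$.
Finitely many elements of $F$ which generate $C(X)$ over $C$ therefore generate over
$C_0$ the function field of a model $X_0/C_0$ of $X$. Every point of
$X_0(\bar C_0)$ is a zero of an element of $F^*$, hence visible. By assumption
$\bar C_0$ is dense in $C$. So the closed set $V$ is dense in $X(C)$.
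\end{proof}

\section{Detecting a valuation from a section}\label{sec:fixed}

\subsection{The model over the field of moduli}\label{sec:setup}
Let $k$ be as in the Main Result and let $X/k$ be a projective hyperbolic curve.
Let $k_1$ be the closure in $k$ of the relative algebraic closure of the field
generated over $\bQ_p$ by the moduli point of $X$. After a finite Galois extension
of $k$ we have
\begin{equation}\label{eq:model}
X=X_1\times_{k_1}k
\end{equation}
for a curve $X_1/k_1$. We assume this in Sections~\ref{sec:fixed} and
\ref{sec:kummer}. Let $\bar k_1$ be the algebraic closure of $k_1$ in $\bar k$, and
$C$ its completion. Then Proposition~\ref{prop:allvisible} applies to $X_{1,C}$.
The universal cover $\tilde X_1$ satisfies
$\tilde X=\tilde X_1\times_{\bar k_1}\bar k$. Further finite extensions of $k$ change
neither $\bar k_1$ nor $\tilde X_1$.

The group $\pi_1(X_1)$ acts on the compact Hausdorff space $T=\varprojlim Y^\an$,
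where $Y$ runs through the finite subcovers of $\tilde X_1\to X_1$. For
$x=(y)\in T$ put $\cH_x=\varinjlim\cH(y)$. This henselian field contains
$\bar k_1$. It is Galois over the completed residue field of the image of $x$ in
$X_1^\an$, and the Galois group is the stabilizer of $x$.

\begin{lem}\label{lem:divisible}
The group $\cH_x^*$ is divisible.
\end{lem}
\begin{proof}
Since $\cH_x$ is henselian of characteristic $0$, it suffices to find roots in its
completion. We may thus work with the covers $Y$ of $X_{1,C}$. If $y\in Y$ is of
type $1$, then $\cH(y)=C$. Otherwise $C(Y)$ is dense in $\cH(y)$, and we need only an
$n$-th root of $f\in C(Y)^*$. All points of $Y(C)$ are visible.
Proposition~\ref{prop:roots} with $K=\{y\}$ gives a cover of $Y$, namely the total
space of the torsor, with a point above $y$ whose residue field contains such a
root. In a Galois cover which dominates it, this holds at every point above $y$.
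\end{proof}

\subsection{The fixed point}
A section $s$ of $\pi_1(X/k)$ induces $\varphi:\Gal_k\to\pi_1(X_1)$, hence an action
of $\Gal_k$ on $T$. The existence part of the next theorem is a variant of the
results of \cite{PS, HM}.

\begin{thm}\label{thm:fixed}
If the $\ell$-adic cyclotomic character of $k$ has infinite image for some
$\ell\ne p$, then $\Gal_k$ has exactly one fixed point in $T$.
\end{thm}
\begin{proof}
Let $P\subset\Gal_k$ be the wild inertia group. Let $N$ be the normal subgroup of
$\Gal_k$ such that $N/P=\bZ_\ell(1)$ is the $\ell$-part of tame inertia. Let
$Z\subset T$ consist of the points $x$ whose stabilizer $N_x$ maps onto $N/P$. We
claim that $Z$ is a single $N$-orbit.

The claim implies the theorem. Indeed, let $k'/k$ be finite Galois. The group
attached to $k'$ is $N'=N\cap\Gal_{k'}$, and the set attached to $k'$ contains $Z$,
because an $\ell$-Sylow subgroup of $N$ meets $N'$ in an $\ell$-Sylow subgroup. So $Z$
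lies in one $N'$-orbit for every $k'$, and is therefore a point. This point is
fixed, as $N$ is normal. Conversely every fixed point lies in $Z$.

To prove the claim, let $\ell^j$ be the $\ell$-part of the absolute ramification
index of $k$, and let $\varpi$ be an $\ell^j$-th root of $p$. Adjoining $\varpi$ and
$\mu_{2\ell}$ does not change $N$, so we may assume that they lie in $k_1$. The Kummer
character $\chi$ of $\varpi$ generates $\Hom(N,\mu_\ell)$. A point $x$ lies in $Z$ if
and only if $\chi$ is nontrivial on $N_x$, and then $\chi$ generates
$\Hom(N_x,\mu_\ell)$.

Let $Y$ range over the subcovers with $\pi_1(Y)\supset\varphi(N)$. Let
$Z_Y\subset Y^\an$ be the closed set of points $y$ such that $\varpi$ is not an
$\ell$-th power in $\cH(y)$. Then $T/N=\varprojlim Y^\an$ and $Z/N=\varprojlim Z_Y$.

\emph{Existence.} By compactness it suffices to show $Z_Y\neq\emptyset$. Otherwise
the Kummer torsor of $\varpi$ is a topological cover of $Y^\an$. This space has the
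homotopy type of a finite graph, so $\chi$ lifts to a character
$\pi_1(Y)\to\bZ_\ell$. Via $\varphi$ we get a $\bZ_\ell$-valued character of an open
subgroup $G'\supset N$ of $\Gal_k$ which is nontrivial, hence injective, on $N/P$.
Then $G'$ acts trivially on $\bZ_\ell(1)$, contrary to the assumption.

\emph{Uniqueness.} Suppose that $x_1\ne x_2$ in $Z/N$, and choose $Y$ on which
their images $y_1,y_2$ differ. By weak approximation there is a rational function
$g$ on $Y$ with $|g(y_1)|^\ell<|\varpi|<|g(y_2)|^\ell\le\infty$. The
$\mu_\ell$-torsor defined by $g^\ell-\varpi$ ramifies only at zeros of this function,
and these lie outside $Z_Y$. By Lemma~\ref{lem:divisible}, for $x\in Z$ the group
$(\cH_x^{N_x})^*/\ell$ embeds into $\Hom(N_x,\mu_\ell)$, so it is cyclic of order
$\ell$ and generated by $\varpi$. The class of the torsor at $x$ is thus
$\varpi^{i(x)}$ for a function $i:Z/N\to\bZ/\ell$, with $i(x_1)=1$ and $i(x_2)=0$.

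An isomorphism of torsors at a point extends to a neighbourhood at some finite
level, so $i$ is locally constant. After enlarging $Y$ it comes from a locally
constant function on $Z_Y$. Hence $Z_Y=Z_1\sqcup Z_2$ with closed sets
$Z_1\ni y_1$ and $Z_2\ni y_2$. Choose an open set $U\supset Z_1$ in $Y^\an$ with finite
boundary, whose closure avoids $Z_2$. The Kummer torsor of $\varpi$ is trivial near
$\partial U$, so we can glue its restriction to $U$ to the trivial torsor outside $U$.
The resulting character of $\pi_1(Y)$ induces an element of $\Hom(N,\mu_\ell)$ which is
nontrivial on the stabilizers above $x_1$ and trivial on those above $x_2$. No power
of $\chi$ has this property.
\end{proof}

\section{Detecting a rational point from a valuation}\label{sec:kummer}

We keep the notation of Section~\ref{sec:fixed}. Let $x\in T$ be fixed by $\Gal_k$.
Then $\Gal_k$ acts on $\cH=\cH_x$, extending its action on $\bar k_1$. We look for an
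equivariant $\bar k_1$-embedding $\cH\to\bar k$.

\subsection{The Kummer map}
For finite $L/k$ let $H_L$ be the completion of the henselian field $\cH^{\Gal_L}$.
Completion does not change the multiplicative group modulo $p^n$-th powers. By
Lemma~\ref{lem:divisible}, the action of $\Gal_L$ on roots in $\cH$ defines
\[
\kum_L:H_L^*\to\rH^1(L,\bZ_p(1))=\widehat{L^*}.
\]
These maps have the following properties.
\begin{enumerate}
\item[(K1)] They commute with inclusions and conjugation, and with the norm for
$L'/L$ if $[H_{L'}:H_L]=[L':L]$. On $(\bar k_1\cap L)^*$ they are the natural maps.
\item[(K2)] The induced map $H_L^*/p\to L^*/p$ is injective.
\item[(K3)] For $f\neq0,1$ the symbol $\{\kum_L(f),\kum_L(1-f)\}$ vanishes in
$K_2(L)/p^n$ for all $n$.
\end{enumerate}
Indeed, let $\Gamma$ be the image of $\Gal_L$ in $\Aut(\cH)$. Then
$H_L^*/p^n=\rH^1(\Gamma,\mu_{p^n})$ and $\kum_L$ is inflation, which gives (K1) and
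(K2). As $\rH^1(\cH,\mu_{p^n}^{\otimes2})=0$, the group
$\rH^2(\Gamma,\mu_{p^n}^{\otimes2})$ injects into $\rH^2(H_L,\mu_{p^n}^{\otimes2})$.
So the Steinberg relation holds in the cohomology of $\Gamma$, and hence in that of
$\Gal_L$. Now (K3) follows from the Merkurjev--Suslin isomorphism
$K_2(L)/p^n\cong\rH^2(L,\mu_{p^n}^{\otimes2})$, see \cite{MS}.

Let $\partial:k\to k$ be a continuous derivation, extended to $\bar k$. The
homomorphism $a\mapsto\partial a/a$ is bounded on $L^*$, so it extends to
$\lambda_\partial:\widehat{L^*}\to L$. For small $h\in H_L$ put
\[
D_\partial(h)=\lambda_\partial(\kum_L(\exp h)).
\]
This extends to a $\bQ$-linear, $\Gal_k$-equivariant map
$D_\partial:\bigcup_LH_L\to\bar k$. It sends $H_L$ into $L$ and agrees with $\partial$
on $\bar k_1$.

\subsection{The Leibniz rule}
Let $R$ be a commutative $\bQ$-algebra and $E$ a field of characteristic $0$. A
$\bQ$-linear map $D:R\to E$ is a \textbf{derivation along} a map $\psi:R\to E$ if
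$D(gh)=\psi(g)D(h)+\psi(h)D(g)$ for all $g,h$. If $D(h_0)\ne0$, then $D$ determines
$\psi$:
\begin{equation}\label{eq:psi}
\psi(h_0)=\frac{D(h_0^2)}{2D(h_0)},\qquad
\psi(g)=\frac{D(gh_0)-\psi(h_0)D(g)}{D(h_0)}.
\end{equation}

\begin{lem}\label{lem:leibniz}
Let $D,D':R\to E$ be $\bQ$-linear and linearly independent over $E$, and put
$\bD=(D,D')$. If $\bD(h)\wedge\bD(h^2)=0$ for all $h\in R$, then $D$ and $D'$ are
derivations along a common ring homomorphism $\psi:R\to E$.
\end{lem}
\begin{proof}
The hypothesis is a polynomial identity, so we may extend scalars and assume that
$R$ is an $E$-algebra and $\bD$ is $E$-linear. On any large finite dimensional
subspace, $D$ and $D'$ are coprime linear forms with $D(h)D'(h^2)=D'(h)D(h^2)$. Hence
there is a unique linear form $\psi$ with $\bD(h^2)=2\psi(h)\bD(h)$. Polarization
gives the Leibniz rule. Put $b(f,g)=\psi(fg)-\psi(f)\psi(g)$. Expanding
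$\bD((fg)h)=\bD((fh)g)$ yields $b(f,g)\bD(h)=b(f,h)\bD(g)$. Choose $h$ with
$\bD(h)\notin E\cdot\bD(g)$ to get $b(f,g)=0$. Finally $\psi\ne0$, so $\psi(1)=1$.
\end{proof}

\subsection{The nondegenerate case}
We use the standard fields of Appendix~\ref{sec:app}.

\begin{thm}\label{thm:nondeg}
Assume that $D_\partial\neq0$ for some $\partial$. Then there is a
$\Gal_k$-equivariant $\bar k_1$-embedding $\psi:\cH\to\bar k$. Every isometric
equivariant embedding $\cH\to\bar k$ over $\bar k_1$ equals $\psi$.
\end{thm}
\begin{proof}
Let $L/k$ be finite and standard, and so large that $D_\partial(h_0)\ne0$ for some
$h_0\in H_L$. Multiplying $\partial$ by a power of $p$, we may assume
$\partial\OO_L\subset\OO_L$. Take $c_n$, $L_n=L(c_n)$ and $\lambda_n,\lambda_n'$ as in
Lemma~\ref{lem:twoder}, and put
\[
\delta_n=(\lambda_n,\lambda'_n)\circ\kum_{L_n}:H_{L_n}^*\to(\OO_{L_n}/p^n)^2 .
\]
Apply (K3) to $f=(1+u)/2$. Since $\delta_n(2)=0$, we get
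\begin{equation}\label{eq:steinberg}
\delta_n(1+u)\wedge\delta_n(1-u)=0\qquad\text{for }u\in\fm_{H_{L_n}}.
\end{equation}

Fix a non-principal ultrafilter on the indices $n$. Let $E$ be the quotient of
$(\prod_n\OO_{L_n})[1/p]$ by the sequences which tend to $0$ along it. This is a field
with absolute value $\lim|a_n|$, and a sequence of classes in $\OO_{L_n}/p^n$ defines
an element of $E$. Let $R^+=\prod_n\OO_{H_{L_n}}$ and $R=R^+[1/p]$. We embed $L$ into
$E$ and $H_L$ into $R$ diagonally. The formula
\[
\bD(h)=p^{-2}\big(\delta_n(\exp(p^2h_n))\big)_n,\qquad h=(h_n)\in R^+,
\]
defines a $\bQ$-linear map $\bD=(D,D'):R\to E^2$ which is bounded on $R^+$.

Let $h\in R^+$ and $\tau=p^j$ with $j\ge2$. Componentwise we have
\[
\log(1\pm\tau h)\in\pm\tau h-\tfrac12\tau^2h^2+p^{-1}\tau^3R^+ .
\]
So \eqref{eq:steinberg} gives
\[
0=\bD(\log(1+\tau h))\wedge\bD(\log(1-\tau h))
=-\tau^3\,\bD(h)\wedge\bD(h^2)+O(|\tau|^4).
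\]
Letting $j\to\infty$ we find $\bD(h)\wedge\bD(h^2)=0$.

On $H_L$ we have $D=D_\partial$. The subring
$R_1=(\prod_n\OO_{L_n}\cap\bar k_1)[1/p]$ of $R$ has a natural homomorphism $\iota$ to
$E$. By (K1), the restrictions of $D$ and $D'$ to $R_1$ are induced by $\partial$ and by
the derivations $\partial'_n$ of Lemma~\ref{lem:twoder}. In particular they are
derivations along $\iota$, and $c=(c_n)$ satisfies $D(c)=0$ and $D'(c)\neq0$. As
$D(h_0)\ne0$, the maps $D$ and $D'$ are independent. Lemma~\ref{lem:leibniz} provides a
ring homomorphism $\psi:R\to E$.

Formula \eqref{eq:psi} for $D'$ on $R_1$ shows that $\psi=\iota$ there. So $\psi$ is
the identity on $\bar k_1\cap L$. Formula \eqref{eq:psi} for $D$ shows that $\psi$ maps
$H_L$ into $L$, and that this restriction depends only on $D_\partial$, up to a scalar
factor. As $L$ grows, we obtain a $\bar k_1$-embedding $\psi:\bigcup_LH_L\to\bar k$. It is
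the unique map along which $D_\partial$ is a derivation, so it is equivariant.

An isometric equivariant $\bar k_1$-embedding $\psi':\cH\to\bar k$ extends to maps
$H_L\to L$. By equivariance, $\kum_L(f)$ is the class of $\psi'(f)$. Thus
$D_\partial=\partial\circ\psi'$ is a derivation along $\psi'$, and $\psi'=\psi$.
\end{proof}

\subsection{The degenerate case}
The following argument with principal units is in the spirit of the Galois
characterization of $p$-adic fields \cite{Po}.

\begin{prop}\label{prop:deg}
Assume that $\kappa_0$ is algebraic over $\bF_p$ and has an extension of degree $p$.
If $D_\partial=0$ for all $\partial$, then $\cH=\bar k_1$.
\end{prop}
\begin{proof}
The field $k_0$ is the completion of an algebraic extension of $\bQ_p$, so
$k_0\subset k_1$. Let $L/k$ be finite and standard with absolute ramification index
$e>p$. Such fields are cofinal. The constant field $L_0$ lies in $H=H_L$, and it
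suffices to prove $H=L_0$. Let $\pi\in L_0$ be a uniformizer of $L$. We first show
\begin{equation}\label{eq:notpower}
\pi\notin H^{*p}\,(1+\fm_H).
\end{equation}
Let $L_0'/L_0$ be unramified of degree $p$. Then $L'=LL_0'$ and $H_{L'}=HL_0'$ are
unramified of degree $p$ over $L$ and $H$. All elements of $H^{*p}(1+\fm_H)$ are norms
from $H_{L'}$. If $\pi$ were among them, (K1) would give $\pi\in N(L'^*)L^{*p}$, which is
impossible for a uniformizer.

It follows that for all $b_0,\dots,b_{p-1}\in H$
\begin{equation}\label{eq:orth}
\Big|\sum_{j=0}^{p-1}\pi^jb_j^p\Big|=\max_j|\pi^jb_j^p| .
\end{equation}
Indeed, if $|\pi|\notin|H^*|^p$, the nonzero terms have distinct absolute values.
Otherwise $\pi=b^pu$ with a unit $u$. By \eqref{eq:notpower} the residue $\bar u$ is not
a $p$-th power, so $1,\bar u,\dots,\bar u^{p-1}$ are independent over the $p$-th powers.

Let $h\in\OO_H$ and $w=1+\pi h^p$. A power of $w$ is the exponential of a small
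element, so all $\lambda_\partial$ kill $\kum_L(w)$. By Lemma~\ref{lem:kernel} and (K2)
we have $w=cg^p$ with $c\in L_0^*$ and $g\in H^*$. The residue field of $L_0$ is perfect,
so \eqref{eq:notpower} shows that the valuation of $c$ is divisible by $p$. We may
therefore take $c$ and $g$ to be units. Write $c\equiv\sum_{j<p}\pi^jc_j^p \pmod p$ with
$c_j\in\OO_{L_0}$. Then
\[
(c_0g-1)^p+\pi(c_1g-h)^p+\sum_{2\le j<p}\pi^j(c_jg)^p\equiv0\pmod{p\OO_H}.
\]
By \eqref{eq:orth} and $e>p$ we get $c_0g\equiv1$ and $c_1g\equiv h$ modulo $\pi\OO_H$.
Thus $\OO_H=\OO_{L_0}+\pi\OO_H$. Since $L_0$ is complete, $H=L_0$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

We prove part (2) and the sufficiency in part (1). The hypotheses persist under
finite extensions of $k$. In (1), an extension of $\kappa_0$ of degree $\ell$ exists
exactly when the $\ell$-adic cyclotomic character has infinite image. So
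Theorem~\ref{thm:fixed} is available in both cases.

\subsection{Projective curves}
If an open normal subgroup of $\Gal_k$ has exactly one fixed point in
$\tilde X(\bar k)$, then so has $\Gal_k$. We may therefore assume \eqref{eq:model}. Let
$x\in T$ be the unique fixed point and $\cH=\cH_x$.

A fixed point in $\tilde X(\bar k)$ is an equivariant $\bar k_1$-morphism
$\Spec\bar k\to\tilde X_1$. An equivariant $\bar k_1$-embedding $\cH\to\bar k$ yields such
a morphism, by composition with $\Spec\cH\to\tilde X_1$. Conversely, such a morphism
defines a fixed point of $T$, which must be $x$. At each finite level it is defined over
a finite, hence complete, extension of $k$. So it comes from an isometric equivariant
$\bar k_1$-embedding $\cH\to\bar k$.

If some $D_\partial$ is nonzero, Theorem~\ref{thm:nondeg} therefore gives exactly one
fixed point. This is the case for non-isotrivial $X$: there is then an element
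$t\in k_1\setminus k_0$, and by Lemma~\ref{lem:kernel} some $\partial$ has
$D_\partial(t)=\partial t\neq0$. If all $D_\partial$ vanish, we are in part (1). Then
$\cH=\bar k_1$ by Proposition~\ref{prop:deg}, and again there is exactly one fixed point.

\subsection{Affine curves}
Let $X$ be affine and $s$ a section. Let $\Delta_i$ be a cofinal decreasing sequence of
characteristic open subgroups of $\pi_1(X_{\bar k})$. We take them so small that the
corresponding covers have genus $\ge2$ and ramify at every cusp. Let $Y_i/k$ be the smooth
compactification of the cover with group $\Delta_i\,s(\Gal_k)$. If $Y_i$ is isotrivial,
then its finite automorphism group, the quotient map to the compactification of
$X_{\bar k}$, and the branch locus are defined over $\bar k_0$. So $X$ is isotrivial as
well. Thus the projective case applies to the sections of $\pi_1(Y_i/k)$ induced by $s$.
The maps $\tilde X\to\tilde Y_i\to Y_i$ give an equivariant bijection
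$\tilde X(\bar k)=\varprojlim\tilde Y_i(\bar k)$. Each term has exactly one fixed point,
and hence so has the limit. \qed

\section{Sections without rational points}\label{sec:exotic}

It remains to prove the necessity in (1), and (3). One family of curves serves for both.

\subsection{The curve}\label{sec:curve}
Let $v$ be the normalized valuation of $k$ and $e=v(p)$. Choose a prime $d>2e$ different
from $p$. Let $X/\bQ_p$ be the smooth projective curve of genus $(d-1)^2$ given by
\[
y^d=p^2+t^d+p^{-1}t^{2d}.
\]
For $t\in k$ the right side has valuation $2e$ if $v(t)>0$, and $2dv(t)-e$ if $v(t)\le0$.
Neither is divisible by $d$, and $p^{-1}$ is not a $d$-th power. Hence $X(k)=\emptyset$.

On the other hand, $X$ splits over the annulus $|p|^{2/d}<|t|<|p|^{1/d}$. So it has points
over tame extensions $\bQ_p(p^{1/m})$. Fix an irrational $\gamma\in(1/d,2/d)$. For a complete
discretely valued field $F\supset\bQ_p$, complete $F(t)$ for the Gauss norm with
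$|t|=|p|^\gamma$, and adjoin compatible roots $t^{1/m}$ for all $m$ prime to $p$. Call the
result $F^\natural$. Then $X(F^\natural)\neq\emptyset$. The field $F$ is algebraically closed
in $F^\natural$, and the maximal tame extension of $F$ generates that of $F^\natural$. So
\begin{equation}\label{eq:natural}
\Gal_{F^\natural}\to\Gal_F\quad\text{is surjective with pro-$p$ kernel.}
\end{equation}

\subsection{A lifting lemma}
We write $\mu=\mu_{p^\infty}$ and $M^\vee=\Hom(M,\mu)$.

\begin{lem}\label{lem:lift}
Let $F$ be the completion of an infinite unramified extension of $\bQ_p$ of degree prime to
$p$, and $G=\Gal_F$. Let $\Pi\to Q$ be a surjection of topologically finitely generated
profinite groups with pro-$p$ kernel. Let $f:G\to Q$ be a surjection through which the action
on $\mu$ factors. If $f^*$ kills the kernel of $\rH^2(Q,\mu)\to\rH^2(\Pi,\mu)$, then $f$ lifts
to $\Pi$.
\end{lem}
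\begin{proof}
Let $F_j$ run through the finite extensions of $\bQ_p$ in $F$. For a finite $\bF_p[G]$-module
$M$, the group $\rH^i(G,M)$ is the increasing union of the $\rH^i(F_j,M)$ for large $j$. By
Tate duality \cite{Se} II \S5, the cup products into $\rH^2(G,\mu)\cong\bQ_p/\bZ_p$ are
nondegenerate at each of these levels. By the Euler characteristic formula, $\rH^1(G,M)$ is
infinite if $M\ne0$.

As $\bQ_p/\bZ_p$ is divisible, there is a homomorphism $c:\rH^2(\Pi,\mu)\to\rH^2(G,\mu)$ with
$c\circ\inf=f^*$. Write $\Pi=\varprojlim Q_i$ with $Q_0=Q$, such that the kernel $M$ of
$Q_{i+1}\to Q_i$ is a finite simple $\bF_p[Q_i]$-module. We construct compatible surjections
$f_i:G\to Q_i$ with $f_i^*=c\circ\inf$ on $\rH^2(Q_i,\mu)$.

Suppose $f_i$ is given. Every $G$-map $M\to\mu$ is a $Q_i$-map, and sends the class of
$Q_{i+1}$ to an element of $\rH^2(Q_i,\mu)$ which dies on $\Pi$, hence on $G$. By duality the
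obstruction in $\rH^2(G,M)$ vanishes, and $f_i$ has a lift $g$. The other lifts are
$g_\xi=\xi\cdot g$ for cocycles $\xi:G\to M$. For $\beta$ in
$B=\rH^2(Q_{i+1},\mu)/\inf\rH^2(Q_i,\mu)$ put
\[
q_\beta(\xi)=g_\xi^*\beta-c(\inf\beta).
\]
This is additive in $\beta$ and depends only on the class of $\xi$. We need a common zero of
all $q_\beta$.

The class $\beta$ restricts to a central extension $1\to\mu\to\tilde M\to M\to1$, on which $G$
acts by conjugation through $g$. Choosing lifts of $\xi$ and $g$, one sees on cocycles that
$q_\beta(\xi)-q_\beta(0)$ is the image of $\xi$ under the connecting map of this extension. Let
$b_\beta:M\times M\to\mu$ be the commutator pairing. There are two cases.

If $b_\beta\ne0$, it is nondegenerate because $M$ is simple. The connecting map is then
quadratic, and its polar form is, up to sign, the cup product for $b_\beta$; see \cite{PR} \S2.
If $b_\beta=0$, then $\beta$ vanishes on $M$. By the Hochschild--Serre spectral sequence such
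classes in $B$ embed into $\rH^1(Q_i,M^\vee)\subset\rH^1(G,M^\vee)$, and the connecting map is,
up to sign, the cup product with the image of $\beta$.

This description shows that $B$ is finite. It also shows that for $\beta\neq0$ and large $j$,
the mean of $\exp(2\pi\sqrt{-1}\,q_\beta)$ over $V_j=\rH^1(F_j,M)$ has absolute value
$|V_j|^{-1/2}$ or $0$. Summing over $\beta$, we see that the proportion of common zeros in $V_j$
tends to $1/|B|$. So there are infinitely many common zeros. A lift which is not surjective comes
from a splitting of $Q_{i+1}\to Q_i$, and there are only finitely many splittings. Hence
$f_{i+1}$ exists.
\end{proof}

\subsection{Both primes are needed}
The necessity in part (1) is contained in the following.

\begin{prop}
If $\kappa\cap\bar\bF_p$ has no extension of degree $p\ell$ for any prime $\ell\ne p$, then the
curve of Section~\ref{sec:curve} has a section over $k$.
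\end{prop}
\begin{proof}
It suffices to find a section over $F=W(\kappa\cap\bar\bF_p)[1/p]\subset k$. Put $G=\Gal_F$. If
the residue field of $F$ has no extension of degree $p$, then ${\rm cd}_p\,G\le1$. So
\eqref{eq:natural} splits, and the $F^\natural$-point gives a section.

Otherwise the residue field has Galois group $\bZ_p$. Then Lemma~\ref{lem:lift} applies to $F$,
and ${\rm cd}_\ell\,G\le1$ for all $\ell\neq p$. Call a geometrically connected cover $Y$ of $X_F$
\textbf{good} if $\rH^2(G,\mu)\to\rH^2(\pi_1(Y),\mu)$ is injective. The curve $X_F$ is good, as it
has a point of degree prime to $p$. Let $Y$ be good, and let $U\subset\pi_1(Y_{\bar F})$ be open and
normal in $\pi_1(Y)$. We construct a good cover $Y'\to Y$ with $\pi_1(Y'_{\bar F})\subset U$.
Iteration then gives a tower whose fundamental groups intersect in the image of a section.

Let $A=\pi_1(Y_{\bar F})/U$, with $p$-Sylow subgroup $A_p$. Choose a minimal closed subgroup
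$S\subset\pi_1(Y)/U$ which contains $A_p$ and maps onto $G$. By the Frattini argument $A_p$ is
normal in $S$. The kernel of $S/A_p\to G$ has order prime to $p$ and lies in the Frattini subgroup,
so it is nilpotent. The bound on ${\rm cd}_\ell$ splits this map, and minimality gives
$S\cap A=A_p$. The cover defined by $S$ has degree prime to $p$, so it is good. We may thus assume
that $A$ is a $p$-group.

Let $\Delta$ be the maximal pro-$p$ quotient of $\pi_1(Y_{\bar F})$, and $\pi_1^{(p)}(Y)$ the
induced extension of $G$ by $\Delta$. Let $\Pi$ be its image in $\Aut(\Delta)\times\Aut(\mu)$. As
$\Delta$ has trivial centre, $\pi_1^{(p)}(Y)=\Pi\times_QG$, where $Q=\Pi/\Delta$ is the image of $G$
in $\Out(\Delta)\times\Aut(\mu)$. The cover $Y$ descends to some $F_j$. The image of $\Gal_{F_j}$ is
finitely generated and virtually pro-$p$, and contains $Q$ with index prime to $p$. So $Q$ is open in
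it and finitely generated. Since $Y$ is good, Lemma~\ref{lem:lift} gives a section of
$\pi_1^{(p)}(Y)\to G$.

The images of this section and of $U$ generate an open subgroup, which is $\pi_1^{(p)}(Y')$ for a
cover $Y'$ with geometric fundamental group $U$. Because of the section, $\rH^2(G,\mu)$ injects into
$\rH^2(\pi_1^{(p)}(Y'),\mu)$. The latter injects into $\rH^2(\pi_1(Y'),\mu)$, as the kernel of
$\pi_1(Y')\to\pi_1^{(p)}(Y')$ has no quotient of order $p$. So $Y'$ is good.
\end{proof}

\subsection{Transcendental constants: proof of part (3)}
Let $\Gamma$ be the absolute Galois group of $\bQ_p^\natural$. This field has residue field $\bF_p$,
and $|p|$ is not a $p$-th power in its value group. So $p$ is not a norm from the unramified
extension of degree $p$, and $\rH^2(\bQ_p,\mu)\to\rH^2(\Gamma,\mu)$ is injective.

By Krasner's lemma, $\Gamma=\varprojlim\Gamma_n$ for a sequence of finite quotients. Let $\Pi_n$ be the
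image of $\Gamma$ in $\Gamma_n\times\Aut(\mu)$. Let $Q_n$ be the quotient of $\Pi_n$ by the image of the
kernel of $\Gamma\to\Gal_{\bQ_p}$. Choose a prime $q_n>n$ which does not divide the order of $\Pi_n$, and
let $F_n$ be the completed unramified $\bZ_{q_n}$-extension of $\bQ_p$. Then $\Gal_{F_n}\to Q_n$ is
surjective. By \eqref{eq:natural}, the injectivity just shown, and Lemma~\ref{lem:lift}, it lifts to
$\Pi_n$.

Let $F_*$ be a non-principal ultraproduct of the $F_n$. For fixed $m$, the lifts define pointed
$\Gamma_m$-torsors over $F_n$ for $n\geq m$. Their ultraproducts are compatible in $m$. They define a
homomorphism $\Gal_{F_*}\to\Gamma$ over $\Gal_{\bQ_p}$.

The residue field $\kappa$ of $F_*$ is perfect, and $\bF_p$ is algebraically closed in it because
$q_n\to\infty$. The valuation ring $\OO_{F_*}[1/p]$ is henselian, with divisible value group and residue
field $k=W(\kappa)[1/p]$. Hence $\Gal_{F_*}=\Gal_k$. The $\bQ_p^\natural$-point of the curve $X$ of
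Section~\ref{sec:curve}, with $e=1$, now gives a map $\Gal_k\to\Gamma\to\pi_1(X)$ over $\Gal_{\bQ_p}$.
This is a section over $k$, whereas $X(k)=\emptyset$. \qed

\subsection{Final remark}
Two questions are not settled here. We have no criterion for isotrivial curves when $\kappa_0$ is
transcendental over $\bF_p$. Part (3) shows that the answer does not depend on $\kappa\cap\bar\bF_p$
alone, and that Theorem~\ref{thm:fixed} can hold in the absence of rational points. We also do not know
whether the cyclotomic hypothesis in part (2) is necessary.

\appendix
\section{Constants and derivations of complete fields}\label{sec:app}

\subsection{Standard fields}
For finite $L/k$ define $L_0$ in the same way as $k_0$. An element of the maximal perfect subfield of the
residue field of $L$ has characteristic polynomial over $\kappa$ with coefficients in $\kappa_0$. Hence
$L_0=L\cap\bar k_0$. Continuous derivations of $L$ kill Teichm\"uller representatives, and so kill $L_0$.

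We call $L$ \textbf{standard} if a uniformizer $\pi$ of $L_0$ is a uniformizer of $L$. Epp's theorem
\cite{Ep}, see also \cite{St} Tag 09F9, removes the ramification index of an extension $A\subset B$ of
discrete valuation rings by a finite extension of $A$, provided the maximal perfect subfield of the residue
field of $B$ is separable algebraic over the residue field of $A$. Applied to $\OO_{L_0}\subset\OO_L$, it
shows that standard fields are cofinal among the finite extensions of $k$.

If $L$ is standard and $L_0'/L_0$ is finite, then $LL_0'$ is standard with constant field $L_0'$ and
valuation ring $\OO_L\otimes_{\OO_{L_0}}\OO_{L_0'}$. This is checked separately for unramified and for
Eisenstein extensions. Moreover, let $W\subset\OO_{L_0}$ be the Witt ring of the residue field of $L_0$, and
$\cC\supset W$ a Cohen subring of $\OO_L$. Then
\begin{equation}\label{eq:cohen}
\OO_L=\cC[\pi]=\cC[T]/(P),
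\end{equation}
where $P\in W[T]$ is the Eisenstein polynomial of $\pi$.

\subsection{Two logarithmic derivations}
\begin{lem}\label{lem:twoder}
Let $L$ be standard, and $\partial$ a continuous derivation of $L$ with $\partial\OO_L\subset\OO_L$. Let
$c_n$ be a $p^n$-th root of $p$ and $L_n=L(c_n)$. There are homomorphisms
$\lambda_n,\lambda'_n:L_n^*\to\OO_{L_n}/p^n$, trivial on $\bQ^*$, such that:
\begin{enumerate}
\item $\lambda_n(a)=\partial a/a$, and $\partial_n'a=a\lambda'_n(a)$ defines a derivation
$\partial'_n:\OO_{L_n}\to\OO_{L_n}/p^n$;
\item the form $\lambda_n(a)\lambda_n'(b)-\lambda_n(b)\lambda_n'(a)$ factors through $K_2(L_n)/p^n$;
\item $\partial c_n=0$, while $\partial_n'c_n$ divides a nonzero integer independent of $n$.
\end{enumerate}
\end{lem}
\begin{proof}
The field $L_n$ is standard with constant field $L_{n,0}=L_0(c_n)$. The derivation $\partial$ preserves
$\OO_{L_n}$ and kills a uniformizer $\pi_n\in L_{n,0}$. This defines $\lambda_n$.

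Use \eqref{eq:cohen} for $L_n$, and put $F=W[1/p](c_n)$, with valuation ring $W[c_n]$. The different
$P'(\pi_n)$ of $L_{n,0}$ over $W$ is divisible by that of $F$, hence by $p^n$. So $T\,d/dT$ induces a
$\cC$-linear derivation $\partial_n'$ modulo $p^n$. For a unit $u$ put
$\lambda_n'(\pi_n^ju)=j+\partial'_nu/u$. Both homomorphisms kill $\bZ_{(p)}^*$ and $p=c_n^{p^n}$.

Let $\lambda$ be either of them. For $a\in\OO_{L_n}\setminus\{0,1\}$ we have
$a\lambda(a)+(1-a)\lambda(1-a)=0$, and one of $a$ and $1-a$ is a unit. So the form in (2) vanishes on
$(a,1-a)$. The case $a\notin\OO_{L_n}$ follows from $1-a=-a(1-a^{-1})$.

The different of $L_{n,0}/F$ is generated by $P'(\pi_n)$ and $dc_n/d\pi_n$. This extension is totally
ramified, of a degree $m$ at most the absolute ramification index $e$ of $L$. Its different therefore divides
$m\pi_n^{m-1}$. Hence $\partial'_nc_n$ divides $e!\,p^2$ in $\OO_{L_n}/p^n$.
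\end{proof}

\subsection{The common kernel}
\begin{lem}\label{lem:kernel}
Let $L/k$ be finite and standard, and let $\partial$ range over the continuous derivations of $k$. An element
of $L$ killed by all $\partial$ lies in $L_0$. An element of $\widehat{L^*}$ killed by all $\lambda_\partial$
lies in $\widehat{L_0^*}$.
\end{lem}
\begin{proof}
A continuous derivation of $L$ is an $L$-linear combination of the $\partial$, so we may assume $L=k$. Use
\eqref{eq:cohen} and lift a $p$-basis of $\kappa$ to elements $t_i\in\cC$. Let
$\theta_i=t_i\,\partial/\partial t_i$, with $\theta_i\pi=0$. Let $\Phi$ be the Frobenius lift on $\cC$ with
$\Phi(t_i)=t_i^p$. Each $f\in\cC$ is a unique convergent sum $\sum_\alpha\Phi(f_\alpha)t^\alpha$, over finitely
supported $\alpha$ with $0\le\alpha_i<p$, and
\begin{equation}\label{eq:theta}
(\theta_if)_\alpha=\alpha_if_\alpha+p\,\theta_if_\alpha .
\end{equation}
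If all $\theta_if$ vanish, then $f=\Phi(f_0)$ and all $\theta_if_0$ vanish. By iteration the residue of $f$ lies
in $\kappa_0$. Subtracting its Teichm\"uller lift, dividing by $p$ and repeating, we find $f\in W$. Expansion in
powers of $\pi$ gives the first assertion.

For the second, remove a $\bZ_p$-power of $\pi$. Then the given element $u$ lies in the $p$-completion of
$\OO_k^*$, which is an extension of $\widehat{\kappa^*}$ by $1+\fm_k$. If $u\in1+\fm_k$, the first assertion
applies. Otherwise $u=z^{p^m}w$, where $w\in1+\fm_k$ and the class of $z$ in $\kappa^*/\kappa^{*p}$ is
represented by some $\bar z\notin\kappa^p$. Then $\lambda_{\theta_i}(z)=\theta_i(-p^{-m}\log w)$. Let
$g\in\cC[1/p]$ be the coefficient of $\pi^0$ in $-p^{-m}\log w$. It follows that $\theta_ig$ lies in $\cC$ and
reduces to $\theta_i\bar z/\bar z$.

Put $\tau(f)=f_0$. By \eqref{eq:theta}, $\tau^n\theta_ig=p^n\theta_i\tau^ng$ lies in $p\,\cC$ for large $n$. On
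the other hand, the Cartier operator sends a closed form $\sum a_i\dlog t_i$ over $\kappa$ to
$\sum\tau(a_i)\dlog t_i$, and it fixes $\dlog\bar z$. So $\tau$ modulo $p$ fixes $\theta_i\bar z/\bar z$. Hence
$\theta_i\bar z=0$ for all $i$, contrary to $\bar z\notin\kappa^p$.
\end{proof}

\begin{thebibliography}{Be93}
\bibitem[BPR]{BPR} M.~Baker, S.~Payne, J.~Rabinoff, \emph{On the structure of non-archimedean analytic
curves}, Contemp. Math. 605 (2013).
\bibitem[Be90]{Be90} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields},
AMS, 1990.
\bibitem[Be93]{Be93} V.~Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math.
IH\'ES 78 (1993).
\bibitem[BT]{BT} F.~Bogomolov, Y.~Tschinkel, \emph{Milnor $K_2$ and field homomorphisms}, Surveys in
Differential Geometry XIII (2009).
\bibitem[Ep]{Ep} H.~Epp, \emph{Eliminating wild ramification}, Invent. Math. 19 (1973).
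\bibitem[HM]{HM} Y.~Hoshi, S.~Mochizuki, \emph{Topics surrounding the combinatorial anabelian geometry of
hyperbolic curves IV: Discreteness and sections}, Nagoya Math. J. (2024).
\bibitem[Ko]{Ko} J.~Koenigsmann, \emph{On the `section conjecture' in anabelian geometry}, J. reine angew.
Math. 588 (2005).
\bibitem[Le]{Le} E.~Lepage, \emph{Resolution of nonsingularities for Mumford curves}, Publ. RIMS 49 (2013);
arXiv:1111.5342.
\bibitem[MS]{MS} A.~Merkurjev, A.~Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue
homomorphism}, Izv. Akad. Nauk SSSR 46 (1982).
\bibitem[Mo]{Mo} S.~Mochizuki, \emph{The local pro-$p$ anabelian geometry of curves}, Invent. Math. 138 (1999).
\bibitem[MT]{MT} S.~Mochizuki, S.~Tsujimura, \emph{Resolution of nonsingularities, point-theoreticity, and
metric-admissibility for $p$-adic hyperbolic curves}, RIMS preprint, version of March 2024.
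\bibitem[OA1]{OA1} OpenAI, \emph{\'Etale covers with a prescribed exterior sheet}, preprint, September 2026,
github.com/openai/math.
\bibitem[OA2]{OA2} OpenAI, \emph{The $p$-adic section conjecture}, preprint, September 2026,
github.com/openai/math.
\bibitem[Pa]{Pa} J.~Pajwani, \emph{The valuative section conjecture, \'etale homotopy, and Berkovich spaces},
arXiv:2304.03970.
\bibitem[PR]{PR} B.~Poonen, E.~Rains, \emph{Self cup products and the theta characteristic torsor}, Math. Res.
Lett. 18 (2011); arXiv:1104.2105.
\bibitem[Po]{Po} F.~Pop, \emph{Galoissche Kennzeichnung $p$-adisch abgeschlossener K\"orper}, J. reine angew.
Math. 392 (1988).
\bibitem[PS]{PS} F.~Pop, J.~Stix, \emph{Arithmetic in the fundamental group of a $p$-adic curve}, J. reine
angew. Math. 725 (2017); arXiv:1111.1354.
\bibitem[Sch]{Sch} P.~Scholze, \emph{Perfectoid spaces: a survey}, Current Developments in Mathematics 2012.
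\bibitem[Se]{Se} J.-P.~Serre, \emph{Galois cohomology}, Springer, 1997.
\bibitem[St]{St} \emph{The Stacks Project}, stacks.math.columbia.edu.
\end{thebibliography}

\end{document}
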